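\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CT}{\mathcal T}\newcommand{\CB}{\mathcal B}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\St}{\mathrm{St}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cond}{\mathrm{cond}}\newcommand{\tr}{\mathrm{tr}}\newcommand{\Hom}{\mathrm{Hom}}
\renewcommand{\Re}{\mathrm{Re}\,}\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ov}{\overline}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\title{A linear lower bound for the rank of twists in the converse theorem for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

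\begin{document}

\begin{abstract}
Let $K$ be a global function field and let $n\ge 4m+5$. We construct an everywhere tempered representation $\Pi$ of $\GL_n(\BA_K)$ such that $L(s,\Pi\times\tau)$ is entire and satisfies the standard functional equation for every cuspidal $\tau$ of rank at most $m$, although no automorphic representation agrees with $\Pi$ at almost all places. Hence the rank of the twists in a global converse theorem must grow linearly with $n$. Over number fields we obtain the same conclusion for $n\ge 8m+9$, assuming the Ramanujan conjecture and the Riemann hypothesis in rank at most $m$. The proof inverts the whole family of twists by Rankin--Selberg orthogonality and solves the resulting equation by iteration.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a global field with adele ring $\BA$, and let $\Pi=\otimes\Pi_v$ be an irreducible admissible representation of $\GL_n(\BA)$. Call $\Pi$ \emph{quasi-automorphic} if some automorphic representation has the same components as $\Pi$ at almost all places. For a cuspidal automorphic representation $\tau$ of $\GL_k(\BA)$, the complete $L$-function $L(s,\Pi\times\tau)$ is \emph{nice} if it and $L(s,\tilde\Pi\times\tilde\tau)$ are entire, are bounded in vertical strips, and satisfy
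$$L(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)L(1-s,\tilde\Pi\times\tilde\tau).$$
Our main result is the following.

\begin{thmA}
Let $K$ be a global function field, $m\ge1$ and $n\ge 4m+5$. There is an irreducible admissible representation $\Pi$ of $\GL_n(\BA)$, with trivial central character and with all components tempered, such that
\begin{enumerate}
\item $L(s,\Pi\times\tau)$ is nice for every cuspidal automorphic representation $\tau$ of $\GL_k(\BA)$ and every $k$ with $1\le k\le m$;
\item $\Pi$ is not quasi-automorphic.
\end{enumerate}
At any finite set of places, the components of $\Pi$ can be any given tempered representations with trivial central character.
\end{thmA}

Consider the representations $\Pi$ whose central character is automorphic and whose $L$-function converges in a half-plane. Let $r_K(n)$ be the least $m$ such that, for these $\Pi$, condition (1) implies quasi-automorphy. This number measures how many twists are needed to establish a weak functorial lift to $\GL_n$ by a converse theorem.

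Cogdell and Piatetski-Shapiro proved that $r_K(n)\le n-2$ for $n\ge3$; see \cite{CPS99,CPS02}, and \cite{JL16} for another proof. A conjecture of Jacquet predicts that rank $[n/2]$ is enough. Its local analogue is proved in \cite{Ch,JL18}. Cogdell and Piatetski-Shapiro conjectured much more, namely that twists by characters always suffice for quasi-automorphy; see \cite[p.~166]{CPS94} and \cite[Conjecture 3.2]{Ta}. The classical obstructions do not bear on $r_K(n)$. Piatetski-Shapiro's example for $\GL_4$ differs from an automorphic representation at only finitely many places, and the Shintani zeta functions discussed in \cite{Bo} have no Euler product. To the author's knowledge, it was not known whether $r_K(n)$ is unbounded. Theorem A determines its order of growth: for every function field $K$ and every $n\ge 9$,
$$\left[\frac{n-1}{4}\right]\le r_K(n)\le n-2 .$$
Thus the conjecture of Cogdell and Piatetski-Shapiro fails over function fields, and it cannot be repaired by allowing twists of bounded rank, or of rank $o(n)$.\\

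The proof uses the Ramanujan conjecture and the Riemann hypothesis for the twisting representations, which over function fields are theorems of L.~Lafforgue \cite{La}. For $0<\delta\le 1/2$, consider the following statement.

\medskip
\noindent\textbf{Hypothesis $H(m,\delta)$:} If $\tau,\tau'$ are unitary cuspidal representations of rank at most $m$, then every $\tau_v$ is tempered, and $L(s,\tau'\times\tilde\tau)\neq0$ for $\Re s>1-\delta$.

\begin{thmB}
Let $K$ be a number field satisfying $H(m,\delta)$. Then the conclusions of Theorem A hold for all $n>4(m+1)/\delta$. In particular, the Ramanujan conjecture and the Riemann hypothesis imply that $r_K(n)\ge[(n-1)/8]$ for $n\ge17$.
\end{thmB}

Theorem B is conditional, and we do not know how to remove its hypothesis. We also do not determine the exact value of $r_K(n)$. The construction shows in addition that two natural extra assumptions would not help.

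\begin{thmC}
For the representations $\Pi$ constructed in Theorems A and B, all zeros of $L(s,\Pi\times\tau)$ lie on the line $\Re s=1/2$, for every unitary cuspidal $\tau$ of rank at most $m$. If the prescribed components are self-dual, then $\Pi$ is self-dual.
\end{thmC}

Our argument has a loose parallel in the use of functional equations in Zhang's local converse theorem for $\mathrm U_{2r+1}$ \cite{Zh}. There an inversion theorem of Jacquet and Shalika turns all twists of a given rank into information about a single function, a partial Bessel function. One then records which part of that function the twists control and which part remains free. Our analysis is global, for the function that sends $v$ to the trace of the Satake parameter of $\Pi_v$, and we use it to construct a representation instead of comparing two. Rankin--Selberg orthogonality provides the inversion. The stability of conductors under highly ramified twists, a coarse form of the stability of gamma factors, limits what each twist controls. Bessel functions themselves do not appear.

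Other ingredients also have precedents. Seip \cite{Se} chose coefficients at primes so that an Euler product has prescribed singularities. Gonek \cite{Go} studied a finite Euler product plus its reflection, and the zeros of this sum on the critical line; our formula (\ref{eq:shape}) has the same shape. The counting arguments in \S2 adapt those of Harder \cite{Ha} and of Brumley, Thorner and Zaman \cite{BTZ}.\\

In \S1 we estimate the local factors. In \S2 we study the family of twists, state the general theorem and outline its proof. The inversion formula is established in \S3, and Theorems A and B are proved in \S4. Theorem C is proved in \S5.

\section*{Notation}

Fix a nontrivial character $\psi$ of $K\backslash\BA$. For a finite place $v$, let $q_v$ be the order of the residue field. If $K$ is a function field, let $q$ be the order of its constant field and $g_K$ its genus. We fix $m$ and $n>m$, and we assume $H(m,\delta)$ throughout. For function fields we take $\delta=1/2$; the hypothesis then holds by \cite[Th\'eor\`eme VI.10]{La}. Put
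$$b=m+1\ \text{ for a function field},\qquad b=2m+2\ \text{ for a number field}.$$

Let $\CT$ be a set of representatives for the unitary cuspidal representations of rank at most $m$, modulo the twists $\tau\mapsto\tau\otimes|\det|^{it}$, $t\in\BR$. Put
$$\Gamma_\tau=\{t\in\BR:\tau\otimes|\det|^{it}\cong\tau\}.$$
This group is zero for a number field. For a function field it is $\frac{2\pi}{e\log q}\BZ$, where $e=e(\tau)$ divides the rank of $\tau$. In a term indexed by $\tau$, the symbol $\int_{(c)}dw$ denotes integration over $w=c+it$, $t\in\BR/\Gamma_\tau$.

Let $\lambda_\tau(v)$ be the trace of the Satake parameter of $\tau_v$ if $\tau_v$ is unramified, and let $\lambda_\tau(v)=0$ at the other finite places. Thus $|\lambda_\tau(v)|\le m$. For a function $\phi$ of a complex variable, write $\phi^*(s)=\ov{\phi(1-\bar s)}$.

Let $S_0$ be a finite set of places containing the archimedean ones. For $v\in S_0$, fix an irreducible tempered representation $\Pi_v$ of $\GL_n(K_v)$ with trivial central character. Let $v_0\notin S_0$ be a finite place, to be chosen in \S4. Put $S=S_0\cup\{v_0\}$, and let $\Pi_{v_0}=\St_n$ be the Steinberg representation.

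Implied constants may depend on $K,\psi,m,n,\delta$, on the $\Pi_v$ with $v\in S_0$, and on the exponents chosen along the way. \emph{They do not depend on $v_0$ or on the twisting representations.}

\section{The local factors}

\subsection{Conductors}
We compute the Rankin--Selberg factors of \cite{JPSS83} from Langlands parameters, and we use the same letter for a representation and its parameter. Let $\rho$ be a tempered parameter at $v$ of dimension at most $nm$.

If $v$ is finite, then $L(s,\rho)=\prod_j(1-\beta_jq_v^{-s})^{-1}$ with $|\beta_j|\le1$, and we put $C_v(\rho,t)=q_v^{\cond(\rho)}$. If $v$ is archimedean, then $L(s,\rho)=\prod_j\Gamma_\BR(s+\mu_j)$ with $\Re\mu_j\ge0$, and we put $C_v(\rho,t)=\prod_j(1+|\mu_j+it|)$.

The factor $\gamma(s,\rho,\psi_v)=\varepsilon(s,\rho,\psi_v)L(1-s,\tilde\rho)/L(s,\rho)$ is holomorphic for $0<\Re s<1$ and has absolute value $1$ on $\Re s=1/2$. Uniformly in $v$ and $\rho$,
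\begin{equation}\label{eq:gamma}
|\gamma(\sigma+it,\rho,\psi_v)|\ll C_v(\rho,t)^{1/2-\sigma},\qquad 1/2\le\sigma\le3/4 .
\end{equation}
At archimedean places this is Stirling's formula. At finite places the quotient of $L$-factors is bounded, and the same estimate holds for $\varepsilon(\sigma+it,\rho,\psi_v)$, with equality when $\psi_v$ is unramified.

For global objects put $C=\prod_vC_v$. Let $\ell(\tau,t)=\log (3C(\tau,t))\ge1$. For complex $s$ we write $C(\tau,s)$ and $\ell(\tau,s)$ for the values at $t=\Im s$.

\begin{lem}\label{lem:cond}
Let $\tau,\tau'$ be unitary cuspidal representations of rank at most $m$.
\begin{enumerate}
\item We have $C(\tau'\times\tilde\tau,t'-t)\ll C(\tau',t')^mC(\tau,t)^m$.
\item For $v\in S_0$, we have $C_v(\Pi_v\times\tau_v,t)\gg C_v(\tau_v,t)^n$.
\item We have $\cond(\St_n\times\tau_{v_0})\ge\max\{n\,\cond(\tau_{v_0}),1\}$.
\end{enumerate}
\end{lem}

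\begin{proof}
Let $v$ be archimedean, and let $\rho$ restrict on $\BC^\times$ to the sum of the characters $(z/|z|)^{l_j}(z\bar z)^{iu_j}$. Then
$$C_v(\rho,t)\asymp\prod_j(1+|l_j|+|u_j+t|)^{[K_v:\BR]}.$$
The pairs $(l_j,u_j)$ add under tensor products. So the archimedean parts of (1) and (2) follow from the triangle inequality. At finite places, (1) follows from the bound $\cond(\tau'_v\times\tilde\tau_v)\le m\,\cond(\tau'_v)+m\,\cond(\tau_v)$ of \cite{BH}.

For the remaining assertions, write $\tau_v$ as a sum of parameters $\xi\otimes\Sp(l)$, with $\xi$ an irreducible representation of the Weil group. Suppose that the ramification slope of $\xi$ exceeds all slopes of $\Pi_v$. Then every constituent of $\Pi_v\otimes\xi$ has the slope of $\xi$, so tensoring with $\Pi_v$ multiplies the conductor of $\xi\otimes\Sp(l)$ by exactly $n$. The other summands have conductor bounded in terms of $\Pi_v$ and $m$. This proves (2).

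If $\xi$ is ramified, then $\Sp(n)\otimes\xi\otimes\Sp(l)$ has conductor $nl\,\cond(\xi)=n\,\cond(\xi\otimes\Sp(l))\ge1$. If $\xi$ is unramified, its conductor is $nl-l$. This is positive and at least $n(l-1)=n\,\cond(\xi\otimes\Sp(l))$. This proves (3).
\end{proof}

\subsection{Unramified representations with a given trace}
For $a\in\BC$ with $|a|\le1/2$, put
$$P_a(x)=1-ax+(-x)^{n-1}(\bar a-x).$$

\begin{lem}\label{lem:satake}
Let $n\ge3$. Then $P_a(x)=\prod_{i=1}^n(1-\alpha_ix)$ with $|\alpha_i|=1$, $\prod\alpha_i=1$ and $\sum\alpha_i=a$. Write $-\log P_a(x)=ax+e_a(x)$. For $|x|\le2^{-1/4}$ and $|a|,|a'|\le1/2$,
\begin{align*}
|e_a(x)|&\ll|ax|^2+|x|^{n-1},\\
|e_a(x)-e_{a'}(x)|&\ll|a-a'|\left((|a|+|a'|)|x|^2+|x|^{n-1}\right).
\end{align*}
\end{lem}

\begin{proof}
We have $P_a(x)=(1-ax)(1+u)$ with $u=(-x)^{n-1}(\bar a-x)/(1-ax)$. As a function of $x$, $u$ is a Blaschke product. So $|u|=1$ only when $|x|=1$, and all roots of $P_a$ lie on the unit circle. The sum and product of the $\alpha_i$ are read off from the coefficients. Finally,
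$$e_a(x)=\left(-\log(1-ax)-ax\right)-\log(1+u),\qquad |u|\le|x|^{n-1}.$$
This gives the first estimate. Differentiating in $a$ and $\bar a$ gives the second.
\end{proof}

Let $\Pi_v(a)$ be the unramified representation of $\GL_n(K_v)$ with Satake parameters $\alpha_1,\dots,\alpha_n$. It is tempered and has trivial central character. If $L(s,\tau_v)=\prod_j(1-\beta_{v,j}q_v^{-s})^{-1}$, then
\begin{equation}\label{eq:unr}
L(s,\Pi_v(a)\times\tau_v)=\prod_jP_a(\beta_{v,j}q_v^{-s})^{-1},\qquad
\varepsilon(s,\Pi_v(a)\times\tau_v,\psi_v)=\varepsilon(s,\tau_v,\psi_v)^n .
\end{equation}
The second formula uses $\prod\alpha_i=1$. Its right side does not depend on $a$.

\subsection{The factor in the functional equation}
Put
$$X_\tau(s)=\prod_{v\in S}\gamma(s,\Pi_v\times\tau_v,\psi_v)\prod_{v\notin S}\varepsilon(s,\tau_v,\psi_v)^n .$$
Suppose that $\Pi_v=\Pi_v(a_v)$ for all $v\notin S$, and let $F_\tau(s)=L^S(s,\Pi\times\tau)$ be the Euler product over $v\notin S$. Since all components are unitary, $L^S(1-s,\tilde\Pi\times\tilde\tau)=F_\tau^*(s)$. By (\ref{eq:unr}), the functional equation of $L(s,\Pi\times\tau)$ is therefore equivalent to
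\begin{equation}\label{eq:FE}
F_\tau=X_\tau F_\tau^* .
\end{equation}

\begin{lem}\label{lem:X}
The function $X_\tau$ is holomorphic for $0<\Re s<1$, is $i\Gamma_\tau$-periodic, and satisfies $X_\tau X_\tau^*=1$. For $1/2\le\Re s\le3/4$,
$$|X_\tau(s)|\ll\max\{C(\tau,s)^n,q_{v_0}\}^{1/2-\Re s}.$$
\end{lem}

\begin{proof}
Holomorphy and periodicity hold for each factor. The identity $X_\tau X_\tau^*=1$ holds on $\Re s=1/2$, hence everywhere. The bound follows from (\ref{eq:gamma}) and Lemma \ref{lem:cond}(2),(3).
\end{proof}

\section{The family of twists}

\subsection{Rankin--Selberg $L$-functions}
For $\tau,\tau'\in\CT$, let $L_f(z,\tau'\times\tilde\tau)$ be the Euler product over the finite places. We recall its standard properties \cite{JS81,JPSS83,MW,La}. In $\Re z>0$ it is holomorphic if $\tau\ne\tau'$, and it has simple poles exactly at $1+i\Gamma_\tau$ if $\tau=\tau'$. Over a number field, since the local components are tempered, it satisfies the convexity bound in terms of $C(\tau'\times\tilde\tau,z)$; see \cite[\S5.2]{IK}.

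Over a function field it is a polynomial in $q^{-z}$, divided by $(1-q^{-ez})(1-q^{e(1-z)})$ when $\tau=\tau'$. This polynomial has constant term $1$ and degree $O(1+\log C(\tau'\times\tilde\tau,0))$, and its reciprocal roots have absolute value $q^{1/2}$.

Put $p(z)=1$ if $\tau\ne\tau'$. If $\tau=\tau'$, put $p(z)=(z-1)/(z+1)$ for a number field and $p(z)=1-q^{e(1-z)}$ for a function field. Let $h(z)=p(z)L_f(z,\tau'\times\tilde\tau)$.

\begin{lem}\label{lem:little}
For small $\epsilon>0$ there is $\theta\in[1/2,1)$ with the following property. If $\Re z\ge1-\delta+\epsilon$ and $\Im z=t'-t$, then
$$|\log h(z)|+|h'(z)/h(z)|\ll\left(\ell(\tau',t')+\ell(\tau,t)\right)^\theta .$$
\end{lem}

\begin{proof}
This is Littlewood's argument \cite[Theorem 14.2]{Ti}. Put $\Lambda=\ell(\tau',t')+\ell(\tau,t)$. For $\Re z\ge3/2$ both terms are $O(1)$, by the Euler product.

Consider discs with center $2+i(t'-t)$. On the open disc of radius $1+\delta$, the function $h$ is holomorphic and has no zero. There $\log|h|\le O(\Lambda)$, by the properties recalled above and Lemma \ref{lem:cond}(1). The Borel--Carath\'eodory theorem gives $\log h\ll\Lambda$ on the disc of radius $1+\delta-\epsilon/3$. On the disc of radius $1/2$ we have $\log h\ll1$. By the three circles theorem, $\log h\ll\Lambda^\theta$ on the disc of radius $1+\delta-2\epsilon/3$, for some $\theta<1$. Cauchy's estimate then bounds the derivative on the disc of radius $1+\delta-\epsilon$.
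\end{proof}

We will twice need the estimate
\begin{equation}\label{eq:ram}
\sum_{v<\infty,\ \tau_v\text{ ramified}}q_v^{-1/2}\log q_v\ll\ell(\tau,t)^{1/2}.
\end{equation}
To see this, put $y=\ell(\tau,t)$. The places with $q_v\le y$ contribute $O(y^{1/2})$ by Chebyshev's bound. The others contribute at most $y^{-1/2}\log C(\tau,t)\le y^{1/2}$.

For $\Re z>1$, define
$$D_{\tau',\tau}(z)=\sum_{v\notin S}\lambda_{\tau'}(v)\ov{\lambda_\tau(v)}\,q_v^{-z}\log q_v .$$
This function is periodic under both $i\Gamma_\tau$ and $i\Gamma_{\tau'}$.

\begin{cor}\label{cor:D}
The function $D_{\tau',\tau}$ is meromorphic for $\Re z>1-\delta$. It is holomorphic there if $\tau\neq\tau'$. If $\tau=\tau'$, its poles are the points of $1+i\Gamma_\tau$, and they are simple with residue $1$. For $z$ as in Lemma \ref{lem:little} and at distance at least $\epsilon$ from the poles,
$$D_{\tau',\tau}(z)\ll\ell(\tau',t')^\theta\,\ell(\tau,t)^\theta .$$
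\end{cor}

\begin{proof}
We have $-L_f'/L_f=p'/p-h'/h$, and this function has the stated properties by Lemma \ref{lem:little}. It differs from $D_{\tau',\tau}$ by two kinds of terms, both holomorphic for $\Re z>1/2$. The terms from higher powers of places have sum $O(1)$, because $\Re z\ge1/2+\epsilon$. Each finite place that lies in $S$, or at which $\tau$ or $\tau'$ ramifies, contributes $O(q_v^{-1/2}\log q_v)$. The places in $S$ thus contribute $O(1)$, uniformly in $v_0$, and (\ref{eq:ram}) bounds the rest.
\end{proof}

\subsection{The size of the family}

\begin{prop}\label{prop:count}
For every $B>b$,
$$\sum_{\tau\in\CT}\int_{\BR/\Gamma_\tau}C(\tau,t)^{-B}dt<\infty .$$
\end{prop}

\begin{proof}
\emph{Function fields.} Fix $k\le m$ and an effective divisor $D$ of degree $d$. There are $O(q^d)$ such divisors. So it suffices to show that at most $O((1+d)^{k-1}q^{kd})$ elements of $\CT$ have rank $k$ and conductor $D$.

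Let $J$ be the standard maximal compact subgroup of $\GL_k(\BA)$, and let $J(D)$ be its principal congruence subgroup of level $D$. Let $J_1(D)\supset J(D)$ consist of the elements of $J$ whose last row is $(0,\dots,0,1)$ modulo $D$. Fix an idele $c$ of degree $1$. Each $\tau$ in question has a twist whose central character is trivial at $c$. This twist has a nonzero $J_1(D)$-fixed vector \cite{JPSS81}. It is therefore enough to bound the dimension of the space of cusp forms on
$$c^\BZ\,\GL_k(K)\backslash\GL_k(\BA)/J_1(D).$$
This set maps to the set of vector bundles of rank $k$, taken modulo tensoring with powers of a line bundle of degree $1$. The fibers have at most $[J:J_1(D)]\le q^{kd}$ elements.

Let $x\in\GL_k(\BA)$ give the bundle $V$. Suppose that two consecutive Harder--Narasimhan slopes of $V$ differ by more than $d+2g_K-2$. Let $V'$ be the corresponding step of the filtration, and put $V''=V/V'$. With $\Omega$ the canonical bundle, we have $\Hom(V',V''\otimes\Omega(D))=0$. By Serre duality,
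$$N(K)\backslash N(\BA)/\left(N(\BA)\cap xJ(D)x^{-1}\right)=H^1\left((V'')^\vee\otimes V'(-D)\right)=0,$$
where $N$ is the unipotent radical of the rational parabolic subgroup defined by $V'$. So the value of a cusp form at $x$ equals its constant term along $N$, which is zero.

Up to twist, the remaining bundles have $O((1+d)^{k-1})$ Harder--Narasimhan polygons. Each polygon belongs to $O(1)$ bundles. Indeed, the number of semistable bundles of given rank at most $k$ and given degree is bounded. Also, if $V_1,V_2$ are semistable and $V_1$ has the larger slope, then $\mathrm{Ext}^1(V_2,V_1)$ has bounded order: it vanishes when the slopes differ by more than $2g_K-2$, and otherwise there are finitely many pairs up to a simultaneous twist. This proves the bound.

\emph{Number fields.} For each $\tau$, the set of $t$ with $C(\tau,t)\le Q$ has measure $O(Q)$. There are $O(Q)$ ideals of norm at most $Q$. By a dyadic decomposition, it suffices to prove the following. Let $\tau_1,\dots,\tau_N$ be unitary cuspidal representations of rank $k\le m$, no two of which are twists of each other by a character $|\det|^{it}$. Suppose they have the same conductor $\mathfrak f$, and that $C(\tau_i,0)\le Q$. Then $N\ll Q^{2m+2\epsilon}$ for every $\epsilon>0$.

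Let $\lambda_{ij}(\mathfrak n)$ be the Dirichlet coefficients of $L_f(z,\tau_i\times\tilde\tau_j)$ with the factors at $\mathfrak f$ removed. By Cauchy's identity for Schur functions, the matrix $(\lambda_{ij}(\mathfrak n))_{i,j}$ is positive semidefinite. Its rank is at most the $k$-fold divisor function of $\mathfrak n$. Let $\phi\ge0$ be a smooth function supported in $[1,2]$ with integral $1$. Put $Y=Q^{2m+\epsilon}$ and
$$M_{ij}=\sum_{\mathfrak n}\lambda_{ij}(\mathfrak n)\,\phi(\mathrm N\mathfrak n/Y).$$
Then $M$ is positive semidefinite, of rank at most $Y^{1+o(1)}$ as $Q\to\infty$.

Apply Mellin inversion and move the contour to a line $\Re z=\epsilon'$, with $\epsilon'>0$ arbitrarily small. On this line the removed Euler factors contribute at most $Q^{o(1)}$. The convexity bound and Lemma \ref{lem:cond}(1) give
$$M_{ii}=r_iY+O(Q^{m+o(1)}),\qquad M_{ij}=O(Q^{m+o(1)})\quad(i\ne j),$$
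where $r_i$ is the residue at $z=1$. By Lemma \ref{lem:little}, $r_i=Q^{o(1)}$. Hence
$$Y^{1+o(1)}\ge\mathrm{rank}\,M\ge\frac{(\tr M)^2}{\tr(M^2)}\ge Q^{-o(1)}\min\{N,\,Y^2Q^{-2m}\}.$$
Since $Y^2Q^{-2m}=YQ^\epsilon$, we conclude that $N\le Y^{1+o(1)}$.
\end{proof}

\subsection{The general theorem}

\begin{thm}\label{thm:main}
Assume $H(m,\delta)$ and let $n>2b/\delta$. If $q_{v_0}$ is large enough, there are numbers $a_v$, $v\notin S$, with $|a_v|\le1/2$ and $a_v\ll q_v^{-1/4}$, such that
$$\Pi=\bigotimes_{v\in S}\Pi_v\otimes\bigotimes_{v\notin S}\Pi_v(a_v)$$
is not quasi-automorphic and $L(s,\Pi\times\tau)$ is nice for every cuspidal $\tau$ of rank at most $m$.
\end{thm}

For a function field the condition on $n$ is $n>4(m+1)$, and for a number field it is $n>4(m+1)/\delta$. So Theorem \ref{thm:main} contains Theorems A and B. In both cases $n\ge9$.

We fix real numbers $\sigma_0,\sigma_1,B,B'$ with
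\begin{equation}\label{eq:par}
\frac12+\frac bn<\sigma_0<\sigma_1<\frac12+\frac\delta2,\qquad b<B<B'<n\left(\sigma_0-\frac12\right).
\end{equation}
This is possible because $n>2b/\delta$. Note that $\sigma_1<3/4$ and $2-2\sigma_1>1-\delta$. Put
$$\Sigma_0=\{\sigma_0\le\Re s\le\sigma_1\},\qquad\Sigma=\{1-\sigma_1\le\Re s\le\sigma_1\}.$$

Here is the plan of the proof. We start from a family of functions $g_\tau$ on the narrow strip $\Sigma_0$, decaying like $C(\tau,s)^{-B}$. In \S3 we produce numbers $a_v$ such that, for all $\tau$ at once,
$$\log L^S(s,\Pi\times\tau)=g_\tau(s)+U_\tau(s).$$
The term $U_\tau$ extends to the symmetric strip $\Sigma$ and is $o(\log C(\tau,s))$ there. The functional equation (\ref{eq:FE}) follows if $e^{g_\tau}=1+X_\tau e^{U_\tau^*-U_\tau}$. Since $X_\tau$ decays faster than $C(\tau,s)^{-B}$, this equation for $g$ can be solved by iteration, which we do in \S4.

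\section{Preparations of the proof}

Let $\CB$ be the Banach space of families $g=(g_\tau)_{\tau\in\CT}$, where $g_\tau$ is an $i\Gamma_\tau$-periodic continuous function on $\Sigma_0$, holomorphic in the interior, and
$$\|g\|=\sup_{\tau\in\CT}\ \sup_{s\in\Sigma_0}C(\tau,s)^B|g_\tau(s)|<\infty .$$
We fix $\theta$ as in Corollary \ref{cor:D}, for some $\epsilon<\min\{(\sigma_1-\sigma_0)/2,\ 1+\delta-2\sigma_1\}$. Since $B>b$, Proposition \ref{prop:count} gives
\begin{equation}\label{eq:sum}
\sum_{\tau\in\CT}\int_{(c)}|g_\tau(w)|\,\ell(\tau,w)\,|dw|\ll\|g\|,\qquad\sigma_0\le c\le\sigma_1 .
\end{equation}

\subsection{An inversion formula}
For $g\in\CB$ and $v\notin S$, define
\begin{equation}\label{eq:av}
a_v(g)=\frac{\log q_v}{q_v}\sum_{\tau\in\CT}\frac1{2\pi i}\int_{(\sigma_0)}g_\tau(w)\,\ov{\lambda_\tau(v)}\,q_v^w\,dw .
\end{equation}
The integrand is $i\Gamma_\tau$-periodic, because $\lambda_\tau(v)q_v^{-it}=\lambda_\tau(v)$ for $t\in\Gamma_\tau$. By (\ref{eq:sum}),
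\begin{equation}\label{eq:abound}
|a_v(g)|\ll\|g\|\,q_v^{\sigma_0-1}\log q_v .
\end{equation}
So for $\tau'\in\CT$ the series
$$G_{\tau'}(s)=\sum_{v\notin S}a_v(g)\lambda_{\tau'}(v)q_v^{-s}$$
converges absolutely for $\Re s>\sigma_0$.

\begin{prop}\label{prop:inv}
The function $E_{\tau'}=G_{\tau'}-g_{\tau'}$, defined for $\sigma_0<\Re s\le\sigma_1$, extends to an $i\Gamma_{\tau'}$-periodic continuous function on $\Sigma$, holomorphic in the interior. It depends linearly on $g$, and
$$|E_{\tau'}(s)|\ll\|g\|\,\ell(\tau',s)^\theta,\qquad s\in\Sigma .$$
\end{prop}

\begin{proof}
For $\Re s>\sigma_0$, absolute convergence allows us to sum over $v$ first. We get
\begin{equation}\label{eq:G}
G_{\tau'}(s)=\sum_{\tau\in\CT}\frac1{2\pi i}\int_{(\sigma_0)}g_\tau(w)D_{\tau',\tau}(1+s-w)\,dw .
\end{equation}
Let $\sigma_0<\Re s<\sigma_1$, and move each contour to $\Re w=\sigma_1$. This is justified by Corollary \ref{cor:D} and by the decay or periodicity of $g_\tau$. A pole is crossed only for $\tau=\tau'$. Modulo $i\Gamma_\tau$ it is the single point $w=s$, where the polar part of $D_{\tau,\tau}(1+s-w)$ is $1/(s-w)$. Its contribution is $g_{\tau'}(s)$. Therefore
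\begin{equation}\label{eq:E}
E_{\tau'}(s)=\sum_{\tau\in\CT}\frac1{2\pi i}\int_{(\sigma_1)}g_\tau(w)D_{\tau',\tau}(1+s-w)\,dw .
\end{equation}
By Corollary \ref{cor:D} and (\ref{eq:sum}), the right side converges locally uniformly for $\sigma_1-\delta<\Re s<\sigma_1$. Since $\sigma_1-\delta<1-\sigma_1$, this gives the continuation.

Put $\sigma_2=(\sigma_0+\sigma_1)/2$. If $1-\sigma_1\le\Re s\le\sigma_2$, the point $z=1+s-w$ in (\ref{eq:E}) satisfies $1-\delta+\epsilon\le\Re z\le1-\epsilon$. The bound then follows from Corollary \ref{cor:D} and (\ref{eq:sum}). If $\sigma_2\le\Re s\le\sigma_1$, the point $z$ in (\ref{eq:G}) satisfies $\Re z\ge1+\epsilon$. So $G_{\tau'}(s)\ll\|g\|$, and also $|g_{\tau'}(s)|\le\|g\|$. Linearity and periodicity are clear from (\ref{eq:G}) and (\ref{eq:E}).
\end{proof}

\subsection{The Euler product}
By (\ref{eq:abound}) there is $\kappa\in(0,1]$, independent of $v_0$, such that $|a_v(g)|\le1/2$ for all $v\notin S$ whenever $\|g\|\le\kappa$. Let $\CB_\kappa$ be this closed ball. For $g\in\CB_\kappa$, let $\Pi(g)$ have the fixed components at $v\in S$ and the components $\Pi_v(a_v(g))$ at $v\notin S$.

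\begin{prop}\label{prop:euler}
Let $g\in\CB_\kappa$ and $\tau\in\CT$. The Euler product $L^S(s,\Pi(g)\times\tau)$ converges absolutely for $\Re s>\sigma_0$. There is an $i\Gamma_\tau$-periodic continuous function $U_{\tau,g}$ on $\Sigma$, holomorphic in the interior, such that
$$L^S(s,\Pi(g)\times\tau)=\exp\left(g_\tau(s)+U_{\tau,g}(s)\right),\qquad\sigma_0<\Re s\le\sigma_1 .$$
There is a constant $c_1$, independent of $\tau$ and $v_0$, such that for $g,g'\in\CB_\kappa$ and $s\in\Sigma$,
$$|U_{\tau,g}(s)|\le c_1\ell(\tau,s)^\theta,\qquad|U_{\tau,g}(s)-U_{\tau,g'}(s)|\le c_1\|g-g'\|\,\ell(\tau,s)^\theta .$$
\end{prop}

\begin{proof}
Write $a_v=a_v(g)$. By (\ref{eq:unr}) and Lemma \ref{lem:satake}, the logarithm of the Euler product is $G_\tau(s)+R_\tau(s)$, where
$$R_\tau(s)=\sum_{\substack{v\notin S\\ \tau_v\text{ ramified}}}\sum_ja_v\beta_{v,j}q_v^{-s}+\sum_{v\notin S}\sum_je_{a_v}(\beta_{v,j}q_v^{-s}).$$
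Each inner sum has at most $m$ terms, and $|\beta_{v,j}|\le1$. Let $\Re s\ge1-\sigma_1$. Then $|q_v^{-s}|\le q_v^{-1/4}$, and by (\ref{eq:abound})
$$|a_vq_v^{-s}|\ll\|g\|\,q_v^{\sigma_0+\sigma_1-2}\log q_v,\qquad\sigma_0+\sigma_1-2<-\tfrac12 .$$
By (\ref{eq:ram}), the first sum in $R_\tau$ is $O(\|g\|\ell(\tau,s)^{1/2})$; it is linear in $g$. The series $\sum_v|a_vq_v^{-s}|^2$ converges uniformly. So does $\sum_vq_v^{-(n-1)/4}$, because $n\ge9$. By Lemma \ref{lem:satake}, the second sum in $R_\tau$ therefore converges uniformly and is $O(1)$. By the same lemma, it changes by $O(\|g-g'\|)$ when $g$ is replaced by $g'$.

The function $R_\tau$ is $i\Gamma_\tau$-periodic, since for $t\in\Gamma_\tau$ multiplication by $q_v^{-it}$ permutes the $\beta_{v,j}$. Now take $U_{\tau,g}=E_\tau+R_\tau$, apply Proposition \ref{prop:inv}, and recall that $\theta\ge1/2$.
\end{proof}

\section{Proof of the main theorem}

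For $g\in\CB_\kappa$ and $s\in\Sigma$, put
$$\Theta_{\tau,g}(s)=X_\tau(s)\exp\left(U_{\tau,g}^*(s)-U_{\tau,g}(s)\right).$$

\begin{prop}\label{prop:fix}
If $q_{v_0}$ is large enough, then $|\Theta_{\tau,g}|\le1/2$ on $\Sigma_0$ for all $\tau\in\CT$ and $g\in\CB_\kappa$, and there is a unique $g\in\CB_\kappa$ such that
$$g_\tau=\log(1+\Theta_{\tau,g})\quad\text{on }\Sigma_0,\text{ for all }\tau\in\CT .$$
\end{prop}

\begin{proof}
Let $s\in\Sigma_0$, and write $C=C(\tau,s)$ and $\ell=\ell(\tau,s)$. By (\ref{eq:par}), the number $\eta=\sigma_0-1/2-B'/n$ is positive. Lemma \ref{lem:X} gives
$$|X_\tau(s)|\ll\max\{C^n,q_{v_0}\}^{-B'/n-\eta}\le q_{v_0}^{-\eta}C^{-B'}.$$
The points $s$ and $1-\bar s$ have the same imaginary part. So the exponent in $\Theta_{\tau,g}$ has absolute value at most $2c_1\ell^\theta$, by Proposition \ref{prop:euler}. Since $\theta<1$, we have $\ell\exp(2c_1\ell^\theta)\ll C^{B'-B}$. Together with the second estimate in Proposition \ref{prop:euler}, this yields
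$$|\Theta_{\tau,g}(s)|\le c_2q_{v_0}^{-\eta}C^{-B},\qquad|\Theta_{\tau,g}(s)-\Theta_{\tau,g'}(s)|\le c_2q_{v_0}^{-\eta}C^{-B}\|g-g'\|,$$
with $c_2$ independent of $\tau$ and $v_0$.

Choose $v_0$ so that $c_2q_{v_0}^{-\eta}\le\kappa/4$. Then $|\Theta_{\tau,g}|\le1/2$ on $\Sigma_0$. On the disc $|u|\le1/2$, the function $\log(1+u)$ has Lipschitz constant $2$. Hence
$$\Phi(g)_\tau=\log(1+\Theta_{\tau,g})$$
defines a map $\Phi:\CB_\kappa\to\CB_\kappa$ with Lipschitz constant at most $1/2$. It has a unique fixed point.
\end{proof}

From now on $g$ is this fixed point. We write $\Pi=\Pi(g)$, $a_v=a_v(g)$, $U_\tau=U_{\tau,g}$ and $\Theta_\tau=\Theta_{\tau,g}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound $a_v\ll q_v^{-1/4}$ follows from (\ref{eq:abound}), since $\sigma_0<3/4$.

We first prove niceness. Every cuspidal representation of rank at most $m$ is a twist of an element of $\CT$ by a power of $|\det|$, and such a twist only shifts $s$. So let $\tau\in\CT$ and $F_\tau(s)=L^S(s,\Pi\times\tau)$. By Propositions \ref{prop:euler} and \ref{prop:fix}, for $\sigma_0<\Re s<\sigma_1$ we have
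\begin{equation}\label{eq:shape}
F_\tau=e^{U_\tau}(1+\Theta_\tau)=e^{U_\tau}+X_\tau e^{U_\tau^*}.
\end{equation}
The right side is holomorphic in the interior of $\Sigma$. So $F_\tau$ continues to $\Re s>1-\sigma_1$. Since $X_\tau X_\tau^*=1$, in the interior of $\Sigma$ we have
$$X_\tau F_\tau^*=X_\tau e^{U_\tau^*}+X_\tau X_\tau^*e^{U_\tau}=F_\tau .$$
This is (\ref{eq:FE}).

The local $L$-factors at $v\in S$ are holomorphic for $\Re s>0$. Hence $L(s,\Pi\times\tau)$ and $L(s,\tilde\Pi\times\tilde\tau)=\ov{L(\bar s,\Pi\times\tau)}$ are holomorphic for $\Re s>1-\sigma_1$, and they satisfy the functional equation in the interior of $\Sigma$. That equation continues both to entire functions.

Over a function field they are periodic, and so they are bounded in vertical strips. Over a number field, (\ref{eq:shape}), Lemma \ref{lem:X} and the Euler product show that $F_\tau$ grows at most polynomially in $\Im s$ for $\Re s\ge1/2$. The archimedean factors decay exponentially. So $L(s,\Pi\times\tau)$ is bounded in vertical strips to the right of $\Re s=1/2$, and the functional equation gives the same to the left. Thus $L(s,\Pi\times\tau)$ is nice.

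Now suppose that an automorphic representation $\Pi'$ agrees with $\Pi$ at almost all places. By \cite{Lan}, $\Pi'$ is a subquotient of the representation induced from some cuspidal representations $\pi_1,\dots,\pi_r$. So for $v$ outside a finite set $T\supset S$, the Satake parameter $A_v$ of $\Pi_v$ is the direct sum of those of the $\pi_{i,v}$. The eigenvalues of $A_v$ have absolute value $1$. Hence each $\pi_i$ has unitary central character. For real $s>1$,
$$\prod_{i,j}L^T(s,\pi_i\times\tilde\pi_j)=\exp\left(\sum_{v\notin T}\sum_{k\ge1}\frac{|\tr A_v^k|^2}{k\,q_v^{ks}}\right).$$
As $s\to1^+$, each factor on the left tends to infinity or to a nonzero limit, and the factors with $i=j$ tend to infinity; see \cite{JS81,Sh}, and \cite{La} for function fields. The right side stays bounded, because $|\tr A_v|^2=|a_v|^2\ll q_v^{-1/2}$ and $|\tr A_v^k|\le n$. This contradiction shows that $\Pi$ is not quasi-automorphic.
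\end{proof}

\noindent\textbf{Remark:} The following count is only a heuristic. Over a function field, the functional equation for $\tau$ constrains the coefficient of $q^{-ds}$ when the conductor of $\tau$ has degree at most about $2d/n$. This gives roughly $q^{2(m+1)d/n}$ conditions on the roughly $q^d/d$ traces at places of degree $d$. So one may expect Theorem A to hold for $n>2m+2$, close to the bound in Jacquet's conjecture. Our proof loses a factor $2$ because it estimates the terms of (\ref{eq:E}) one at a time.

\section{The Riemann hypothesis and self-duality}

The two propositions of this section together give Theorem C. We keep the representation $\Pi$ of \S4.

\begin{prop}
For every unitary cuspidal $\tau$ of rank at most $m$, all zeros of $L(s,\Pi\times\tau)$ lie on $\Re s=1/2$.
\end{prop}

\begin{proof}
We may assume that $\tau\in\CT$. On the strip $1/2\le\Re s\le\sigma_1$, the function $\Theta_\tau$ is continuous, holomorphic in the interior, and of at most polynomial growth. On the left edge $U_\tau^*=\ov{U_\tau}$, so $|\Theta_\tau|=1$. On the right edge $|\Theta_\tau|\le1/2$. By the Phragm\'en--Lindel\"of principle, $|\Theta_\tau|<1$ in the interior.

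So (\ref{eq:shape}) shows that $F_\tau$ has no zero with $1/2<\Re s<\sigma_1$. It has no zero with $\Re s>\sigma_0$, where its Euler product converges absolutely. The local factors at $S$ do not vanish. The functional equation then excludes zeros with $\Re s<1/2$.
\end{proof}

\begin{prop}
If $\Pi_v$ is self-dual for all $v\in S_0$, then $\Pi$ is self-dual.
\end{prop}

\begin{proof}
Extend each $g'\in\CB$ to all unitary cuspidal representations of rank at most $m$ by the rule $g'_{\tau\otimes|\det|^{it}}(s)=g'_\tau(s+it)$. Then (\ref{eq:av}) and the map $\Phi$ do not depend on the choice of the representatives $\CT$. The formula
$$(\iota g')_\tau(s)=\ov{g'_{\tilde\tau}(\bar s)}$$
defines an isometric involution of $\CB$.

Since $\lambda_{\tilde\tau}(v)=\ov{\lambda_\tau(v)}$, we have $a_v(\iota g')=\ov{a_v(g')}$. Since $P_{\bar a}(\bar x)=\ov{P_a(x)}$, the construction in \S3 then gives $U_{\tau,\iota g'}(s)=\ov{U_{\tilde\tau,g'}(\bar s)}$.

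All $\Pi_v$ with $v\in S$ are self-dual. So $\ov{X_{\tilde\tau}(\bar s)}$ is the function $X_\tau(s)$ formed with $\bar\psi$ in place of $\psi$. This change multiplies $X_\tau$ by $\prod_v\omega_{\tau_v}(-1)^n=1$, where $\omega_\tau$ is the central character of $\tau$.

Therefore $\Phi$ commutes with $\iota$, and its unique fixed point satisfies $\iota g=g$. It follows that every $a_v$ is real. The Satake parameters of $\Pi_v(a_v)$ are then stable under complex conjugation, which on the unit circle is inversion. So $\Pi_v(a_v)$ is self-dual for every $v\notin S$.
\end{proof}

\end{document}
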